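# Sharp Lipschitz truncation and De Giorgi's structure theorem in Wiener space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a log-concave probability measure, in finite or infinite dimension. We prove that every function $u$ of bounded variation coincides with a $\lambda$-Lipschitz function outside a set of measure at most $\operatorname{Var}(u)/\lambda$. The constant $1$ is optimal. This settles the Lusin–Lipschitz problem for $W^{1,1}$ and $BV$ on Wiener space. We then settle the Lipschitz rectifiability problem for sets of finite perimeter in Wiener space. The perimeter measure is concentrated on countably many graphs that are $C^1$ along the Cameron–Martin space, and the set blows up to a half-space at almost every boundary point.

## 1. Introduction

### The problems and previous results

**Rectifiability.** De Giorgi's theorem says that the perimeter measure of a set of finite perimeter in $\mathbb R^n$ is concentrated on countably many $C^1$ hypersurfaces. It also says that the set blows up to a half-space at almost every boundary point.

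In Wiener space, Ambrosio, Miranda and Pallara [AMP] proved that the perimeter measure is concentrated on countably many graphs of *Sobolev* functions. Whether Lipschitz graphs suffice was left open; the question is stated, for example, in the introduction of [CLMN]. Following Hino [Hi], Ambrosio and Figalli [AF] represented the perimeter by a Hausdorff measure. Ambrosio, Figalli and Runa [AFR] proved that blow-ups converge to half-spaces *in mean* with respect to the perimeter measure. This gives almost everywhere convergence along suitable sequences of scales.

**Lusin approximation.** In $\mathbb R^n$, maximal function arguments show that a $BV$ function is $\lambda$-Lipschitz outside a set of measure $C(n)|Du|(\mathbb R^n)/\lambda$; see [Liu, AFP]. In Gaussian spaces, Ambrosio, Bruè and Trevisan [ABT] obtained dimension-free Lusin approximation for $W^{1,p}$ with $p>1$. Shaposhnikov [Sh] extended it to $|\nabla u|\in L\log L$ and recorded the cases $W^{1,1}$ and $BV$ as open.

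I know of no later progress on either problem. We solve both.

### Setting

Let $X$ be a separable Banach space, and let $(\xi_j)\subset X^*$ be a finite or infinite sequence that separates points. Put $\pi_n=(\xi_1,\dots,\xi_n)$ and
$$H=\Big\{h\in X:\ |h|^2:=\sum_j\xi_j(h)^2<\infty\Big\}.$$
We assume that the coordinates map $H$ onto $\ell^2$, or onto $\mathbb R^N$ if there are $N$ of them. Let $(h_j)$ be the corresponding orthonormal basis of $H$. A function $v$ is *$\lambda$-Lipschitz along $H$* if $|v(x+h)-v(x)|\le\lambda|h|$ for all $x\in X$ and $h\in H$.

Throughout, $\mu$ is a Borel probability measure on $X$ such that **each $\mu_n=(\pi_n)_\#\mu$ has a log-concave density**. By [Bor], this includes:

* any log-concave probability density on $\mathbb R^n$;
* an abstract Wiener space $(X,\gamma)$, with $(\xi_j)$ orthonormal in $L^2(\gamma)$, so that $H$ is the Cameron–Martin space;
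* $\gamma$ conditioned on any convex Borel set of positive measure;
* any log-concave probability measure on a Hilbert space $X=H$ that is not concentrated on a closed hyperplane.

Let $\mathrm{Cyl}$ be the set of functions $u_0\circ\pi_n$ with $u_0\in C_b^\infty(\mathbb R^n)$, and put $\nabla u=\sum_j(\partial_{h_j}u)h_j$. For a convex nondecreasing $\Phi:[0,\infty)\to[0,\infty)$ and $u\in L^1(\mu)$, set
$$\mathcal E_\Phi(u)=\inf\Big\{\liminf_k\int\Phi(|\nabla u_k|)\,d\mu:\ u_k\in\mathrm{Cyl},\ u_k\to u\text{ in }L^1(\mu)\Big\}.$$
This functional is lower semicontinuous on $L^1(\mu)$. For $\Phi(t)=t$ we denote it by $\operatorname{Var}(u)$. In Wiener space, $\operatorname{Var}(u)$ is the usual total variation $|D_\gamma u|(X)$ [AMMP, Theorem 4.1].

### Results

**Theorem 1 (sharp Lipschitz truncation).** *For each $\lambda>0$ there is an $L^1(\mu)$-nonexpansive map $P_\lambda:L^1(\mu)\to L^1(\mu)$ with the following properties. Each $P_\lambda u$ has a Borel version that is $\lambda$-Lipschitz along $H$. For every $\Phi$ as above,*
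$$\mathcal E_\Phi(P_\lambda u)\le\mathcal E_\Phi(u),\qquad \Phi(\lambda)\,\mu(P_\lambda u\ne u)\le\mathcal E_\Phi(u).\tag{1}$$
*In particular,*
$$\mu(P_\lambda u\neq u)\le\frac{\operatorname{Var}(u)}{\lambda}.\tag{2}$$

The constant in (2) is optimal. Take $\mu=\gamma$ and $u=\Lambda\xi_1$ with $\Lambda>\lambda$. On each line parallel to $h_1$, a $\lambda$-Lipschitz function agrees with $u$ at most once. The exceptional set therefore has measure $1$, while $\operatorname{Var}(u)=\Lambda$. Now let $\Lambda\downarrow\lambda$.

Let $\mathcal C^1(X)$ be the closure of $\mathrm{Cyl}$ in the norm $\sup|f|+\sup|\nabla f|$. Its elements are continuous on $X$, Lipschitz along $H$, and Fréchet differentiable along $H$ at every point. Their gradients $\nabla f:X\to H$ are bounded and continuous.

**Theorem 2 ($C^1$ Lusin theorem).** *If $\operatorname{Var}(u)<\infty$ and $\lambda,\varepsilon>0$, there is $f\in\mathcal C^1(X)$ with*
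$$\sup|\nabla f|\le\lambda,\qquad \mu(f\ne u)\le \operatorname{Var}(u)/\lambda+\varepsilon .$$

Now let $\gamma$ be a centred nondegenerate Gaussian measure on an infinite-dimensional $X$. For $h\in H$, let $\hat h=\sum_j\xi_j(h)\xi_j\in L^2(\gamma)$. Let $\phi_d$ be the standard Gaussian density on $\mathbb R^d$.

A Borel set $E$ has *finite perimeter* if there is a finite $H$-valued measure $D_\gamma1_E=\nu_E|D_\gamma1_E|$, with $|\nu_E|=1$, such that
$$\int_E(\partial_{h_j}\varphi-\xi_j\varphi)\,d\gamma=-\int\varphi\,\langle\nu_E,h_j\rangle\,d|D_\gamma1_E|\qquad\text{for all }j\text{ and }\varphi\in\mathrm{Cyl}.$$
Put $\sigma_t=\sqrt{1-e^{-2t}}$. The Ornstein–Uhlenbeck semigroup is always defined pointwise, by
$$T_tu(x)=\int u(e^{-t}x+\sigma_tx')\,d\gamma(x').$$
As in [AFR], the blow-ups of $E$ are $E_{x,t}=(E-e^{-t}x)/\sigma_t$, so that $\gamma(E_{x,t})=T_t1_E(x)$. Define the *reduced boundary* and the set of points of density $1/2$ by
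$$\mathcal FE=\Big\{x:\ \lim_{t\downarrow0}\gamma\big(E_{x,t}\,\triangle\,\{\hat\nu>0\}\big)=0\text{ for some unit }\nu\in H\Big\},$$
$$E^{1/2}=\Big\{x:\lim_{t\downarrow0}T_t1_E(x)=\tfrac12\Big\}.$$
Neither set depends on a basis or on a sequence of scales. Let $\mathcal S^{\infty-1}$ be the codimension-one Hausdorff measure of Feyel and de La Pradelle, in the version used in [AF].

A *$C^1$ patch* is a set $\Gamma=\{y+f(y)h_j:y\in K\}$, where $Y=\ker\xi_j$ for some $j$, the set $K\subset Y$ is compact, and $f\in\mathcal C^1(Y)$. We write $\gamma_Y$ for the Gaussian factor of $\gamma$ on $Y$.

**Theorem 3 (structure theorem).** *Let $E$ have finite perimeter. There is a countable union $\Sigma$ of $C^1$ patches with the following properties.*

1. *$|D_\gamma1_E|(X\setminus\Sigma)=0$.*
2. *For each of these patches $\Gamma$ there is a sign $\kappa$ such that*
$$\nu_E=\kappa\,\frac{h_j-\nabla f}{\sqrt{1+|\nabla f|^2}}\qquad |D_\gamma1_E|\text{-a.e. on }\Gamma .$$
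*Moreover, $|D_\gamma1_E|\llcorner\Gamma$ is the image of $\phi_1(f)\sqrt{1+|\nabla f|^2}\,\gamma_Y\llcorner K$ under $y\mapsto y+f(y)h_j$.*
3. *For $|D_\gamma1_E|$-a.e. $x$,*
$$\lim_{t\downarrow0}\gamma\big(E_{x,t}\,\triangle\,\{\widehat{\nu_E(x)}>0\}\big)=0 .$$
4. *$\Sigma\subset\mathcal FE\subset E^{1/2}$, the set $E^{1/2}\setminus\Sigma$ is $\mathcal S^{\infty-1}$-negligible, and $|D_\gamma1_E|=\mathcal S^{\infty-1}\llcorner\mathcal FE$.*

Part 4 is a consequence of the first three parts and the representation theorem of [AF].

### Method

Lunardi, Miranda and Pallara [LMP] showed that the Neumann Ornstein–Uhlenbeck semigroup of a convex domain decreases total variation. In their Bochner identity, the Hessian, curvature and boundary terms all have the same sign. The estimate contains no dimensional constant, so it survives cylindrical approximation.

We apply this idea to a nonlinear operator, the $L^2$ projection $u\mapsto v$ onto the $\lambda$-Lipschitz functions. This operator also decreases total variation. In addition, the constraint is active almost everywhere on $\{u\ne v\}$. Hence
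$$\lambda\,\mu(u\ne v)\le\int|\nabla v|\,d\mu\le\int|\nabla u|\,d\mu .$$

Gradient estimates related to Lemma 4, for Lebesgue measure on convex domains, appear in Łasica and Rybka [LR]. The use of a variational problem in place of a covering argument parallels the obstacle-problem Calderón–Zygmund decomposition of Ouyang, Spector and Stockdale; see [SG, §3.1] for a Gaussian version. That decomposition bounds the size of a function, whereas ours bounds its gradient.

## 2. The projection in finite dimensions

**Lemma 4.** *Let $O\subset\mathbb R^n$ be bounded, open and convex, with smooth boundary. Let $V\in C^\infty(\overline O)$ be convex, let $m=e^{-V}dx$ on $O$, and let $u\in C^\infty(\overline O)$. Let $F,G$ be smooth convex radial functions on $\mathbb R^n$, with $cI\le D^2F\le CI$ for some $c,C>0$. Then the minimizer $w\in W^{1,2}(O)$ of*
$$\int\Big(\tfrac12(w-u)^2+F(\nabla w)\Big)dm$$
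*satisfies $|w|\le\sup|u|$ and $\int G(\nabla w)\,dm\le\int G(\nabla u)\,dm$.*

*Proof.* The minimizer exists and is unique. Truncation gives $|w|\le\sup|u|$. For a vector field $\alpha$, write $\delta\alpha=\operatorname{div}\alpha-\nabla V\cdot\alpha$. Let $N$ be the outer unit normal of $O$, and put
$$\alpha=\nabla F(\nabla w),\qquad\beta=\nabla G(\nabla w).$$
The Euler–Lagrange equation is
$$w-u=\delta\alpha\ \text{ in }O,\qquad \alpha\cdot N=0\ \text{ on }\partial O.$$
This is a uniformly elliptic scalar conormal problem with smooth data. Its bounded weak solution is $C^{1,\theta}$ up to the boundary [Lie, Theorem 2], and hence smooth up to the boundary by Schauder theory [LU, Chapter 10]. We use this regularity only qualitatively.

Since $F$ and $G$ are radial and convex, $\alpha=a\nabla w$ and $\beta=b\nabla w$ with $a>0$ and $b\ge0$. In particular, both fields are tangent to $\partial O$. Direct differentiation gives
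$$-\beta\cdot\nabla(\delta\alpha)=\operatorname{tr}(D\alpha\,D\beta)+D^2V(\alpha,\beta)-\delta(D_\beta\alpha).$$
Differentiating $\alpha\cdot N=0$ in the tangent direction $\beta$ gives $(D_\beta\alpha)\cdot N=-\alpha\cdot D_\beta N$ on $\partial O$. Integrating by parts, we obtain
$$\int\delta\alpha\,\delta\beta\,dm=\int\operatorname{tr}(D\alpha\,D\beta)\,dm+\int D^2V(\alpha,\beta)\,dm+\int_{\partial O}(\alpha\cdot D_\beta N)\,e^{-V}d\mathcal H^{n-1}.$$

The last two terms are nonnegative, because $V$ and $O$ are convex and $\alpha,\beta$ are nonnegative multiples of the same vector. For the first term, put $A=D^2F(\nabla w)$, $B=D^2G(\nabla w)$ and $S=D^2w$. Then
$$\operatorname{tr}(D\alpha\,D\beta)=\operatorname{tr}(ASBS)=\|A^{1/2}SB^{1/2}\|_{HS}^2\ge0 .$$
Finally, by convexity of $G$,
$$\int\big(G(\nabla u)-G(\nabla w)\big)dm\ge\int\beta\cdot\nabla(u-w)\,dm=\int(w-u)\,\delta\beta\,dm=\int\delta\alpha\,\delta\beta\,dm\ge0.\qquad\square$$

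**Proposition 5.** *Let $\mu=\rho\,dx$ be a log-concave probability measure on $\mathbb R^n$. Let $u\in C_b^\infty(\mathbb R^n)$, $M=\sup|u|$ and $\lambda>0$. There is a $\lambda$-Lipschitz function $v$, with $|v|\le M$, that minimizes $\|u-v\|_{L^2(\mu)}$ among all $\lambda$-Lipschitz functions. For every convex nondecreasing $\Phi\ge0$ it satisfies*
$$\Phi(\lambda)\,\mu(u\ne v)\le\int\Phi(|\nabla v|)\,d\mu\le\int\Phi(|\nabla u|)\,d\mu.\tag{3}$$

*Proof.* **Step 1: the second inequality for a measure $m$ as in Lemma 4.** Choose a smooth convex $\psi\ge0$ on $[0,\infty)$ that vanishes exactly on $[0,\lambda]$ and has bounded second derivative. Let $w_k$ be the minimizer in Lemma 4 for
$$F_k(p)=|p|^2/k+k\,\psi(|p|).$$
For every $\lambda$-Lipschitz $z$, minimality gives
$$\tfrac12\|w_k-u\|^2_{L^2(m)}+k\int\psi(|\nabla w_k|)\,dm\le\tfrac12\|z-u\|_{L^2(m)}^2+\lambda^2m(O)/k.\tag{4}$$
Lemma 4 with $G(p)=|p|^2$ shows that $(w_k)$ is bounded in $W^{1,2}(O)$. Let $v$ be the weak limit of a subsequence; then $|v|\le M$.

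By (4) and weak lower semicontinuity, $\int\psi(|\nabla v|)\,dm=0$. Since $O$ is convex, $v$ is $\lambda$-Lipschitz. By (4) again, $v$ minimizes the $L^2(m)$ distance to $u$ among $\lambda$-Lipschitz functions.

Lemma 4 and weak lower semicontinuity give $\int G(\nabla v)\,dm\le\int G(\nabla u)\,dm$ for every smooth convex radial $G\ge0$. Radial mollifications of $\Phi(|\cdot|)$ are of this type and converge locally uniformly. So the same inequality holds for $G=\Phi(|\cdot|)$. Finally, extend $v$ to a $\lambda$-Lipschitz function on $\mathbb R^n$ with $|v|\le M$.

**Step 2: the second inequality for $\mu$.** After a change on a null set, $\rho=e^{-V}$ with $V:\mathbb R^n\to(-\infty,\infty]$ convex and lower semicontinuous. Integrability gives $V(x)\ge a|x|-b$ for some $a>0$ and $b\in\mathbb R$.

Let $V_k$ be the mollification at scale $k^{-2}$ of $x\mapsto\inf_y\{V(y)+k|x-y|\}$. The functions $V_k$ are smooth and convex and converge pointwise to $V$. For large $k$ they satisfy $V_k\ge a|x|-b-1$. Thus $\rho_k=e^{-V_k}1_{B_k(0)}$ converges to $\rho$ in $L^1(\mathbb R^n)$.

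Let $v_k$ be the function given by Step 1 for $\rho_k\,dx$. Along a subsequence, $v_k\to v$ locally uniformly and $\nabla v_k\to\nabla v$ weakly\* in $L^\infty$. The limit $v$ is $\lambda$-Lipschitz and satisfies $|v|\le M$.

For bounded $\lambda$-Lipschitz $z$, we can pass to the limit in $\int(u-v_k)^2\rho_k\le\int(u-z)^2\rho_k$. Unbounded competitors can be truncated, so $v$ is a minimizer for $\mu$. Since all the gradients are uniformly bounded,
$$\int\Phi(|\nabla v|)\rho\le\liminf_k\int\Phi(|\nabla v_k|)\rho=\liminf_k\int\Phi(|\nabla v_k|)\rho_k\le\int\Phi(|\nabla u|)\rho .$$

**Step 3: $|\nabla v|=\lambda$ holds $\mu$-a.e. on $\{u\ne v\}$.** For $\mu$-a.e. $x_0$, the point $x_0$ is interior to $\{\rho>0\}$ and $v$ is differentiable at $x_0$. Suppose that $|\nabla v(x_0)|<\theta<\lambda$ and $u(x_0)>v(x_0)$ at such a point. The case $u(x_0)<v(x_0)$ is symmetric.

Choose $r>0$ such that $u>v$ and $v(x)\ge v(x_0)-\theta|x-x_0|$ on $\overline B_r(x_0)$. Following the ray from $x_0$ to $x$, we find
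$$v(x)\ge v(x_0)+(\lambda-\theta)r-\lambda|x-x_0|\qquad\text{for }|x-x_0|\ge r .$$
Take $\varepsilon>0$ smaller than both $(\lambda-\theta)r$ and $\min_{\overline B_r(x_0)}(u-v)$. Set
$$z(x)=\max\{v(x),\ v(x_0)+\varepsilon-\lambda|x-x_0|\}.$$
This function is $\lambda$-Lipschitz and equals $v$ outside $B_r(x_0)$. Inside the ball, $v\le z\le v+\varepsilon<u$. Near $x_0$ we have $z>v$. Hence $\|u-z\|_{L^2(\mu)}<\|u-v\|_{L^2(\mu)}$, a contradiction.

The first inequality in (3) follows. $\square$

## 3. Proof of Theorem 1

**Construction.** Let $\mathcal L_n$ consist of the functions $z\circ\pi_n$ with $z$ bounded and $\lambda$-Lipschitz. Put $\mathcal L=\bigcup_n\mathcal L_n$, and let $\mathcal K$ be its closure in $L^2(\mu)$. The set $\mathcal K$ is convex and is stable under maxima, minima and the addition of constants. Let $P$ be the nearest-point projection of $L^2(\mu)$ onto $\mathcal K$. It satisfies
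$$\langle u-Pu,\ z-Pu\rangle_{L^2(\mu)}\le0\qquad\text{for all }z\in\mathcal K.\tag{5}$$

Taking $z=Pu\pm1$ shows that $\int Pu\,d\mu=\int u\,d\mu$. Next suppose $u\le w$, and put $q=(Pu-Pw)_+$. Use (5) for $u$ with $z=Pu\wedge Pw$, and for $w$ with $z=Pu\vee Pw$. Adding the two inequalities gives $\langle w-u,q\rangle+\|q\|_2^2\le0$, so $q=0$.

Thus $P$ preserves order and integrals. As in Crandall and Tartar [CT], for any $u,w\in L^2(\mu)$ it follows that
$$\|Pu-Pw\|_1\le\int\big(P(u\vee w)-P(u\wedge w)\big)\,d\mu=\|u-w\|_1 .$$
Hence $P$ extends to a nonexpansive map $P_\lambda$ of $L^1(\mu)$. Its range lies in the $L^1$ closure of $\mathcal L$.

**A Lipschitz version.** Choose $z_k\in\mathcal L$ converging to $P_\lambda u$ almost everywhere. The set on which $\limsup_kz_k$ is finite is Borel, has full measure, and is invariant under translations by $H$. Use $\limsup_k z_k$ on this set and $0$ elsewhere. This version is $\lambda$-Lipschitz along $H$.

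**The estimates.** By Fatou's lemma along subsequences,
$$q_k\to q\text{ in }L^1(\mu)\quad\Longrightarrow\quad\mu(q\ne0)\le\liminf_k\mu(q_k\ne0).\tag{6}$$

First let $u\in\mathrm{Cyl}$. For all large $n$ we may regard $u$ as a function on $\mathbb R^n$. Let $v_n$ be the function given by Proposition 5 for $\mu_n$. Then $v_n\circ\pi_n$ is a nearest point to $u$ in $\mathcal L_n$. The sets $\mathcal L_n$ increase, so this is a minimizing sequence for the distance from $u$ to $\mathcal K$. By the parallelogram identity, it converges to $Pu$ in $L^2(\mu)$. (If there are finitely many coordinates, simply take the last $n$.)

Since $\mu_n$ is absolutely continuous, mollification gives
$$\mathcal E_\Phi(v_n\circ\pi_n)\le\int\Phi(|\nabla v_n|)\,d\mu_n.$$
By (3), (6) and the lower semicontinuity of $\mathcal E_\Phi$,
$$\max\big\{\mathcal E_\Phi(Pu),\ \Phi(\lambda)\mu(Pu\ne u)\big\}\le\int\Phi(|\nabla u|)\,d\mu.\tag{7}$$

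For general $u$, let $u_k\in\mathrm{Cyl}$ converge to $u$ in $L^1(\mu)$. Then $Pu_k\to P_\lambda u$ in $L^1(\mu)$. Apply (7) to $u_k$ and pass to the limit, using (6) and lower semicontinuity. Taking the infimum over all such sequences gives (1). $\square$

Theorem 1 also gives the endpoint $p=1$ of the pointwise inequality in [ABT].

**Corollary 6.** *Let $u$ be Borel with $\operatorname{Var}(u)<\infty$. There is a Borel function $g:X\to[0,\infty]$ such that, for all $x\in X$, $h\in H\setminus\{0\}$ and $t>0$,*
$$|u(x+h)-u(x)|\le|h|\max\{g(x),g(x+h)\},\qquad\mu(g>t)\le4\operatorname{Var}(u)/t .$$

*Proof.* For $k\in\mathbb Z$ let $A_k=\bigcap_{i\ge k}\{u=P_{2^i}u\}$, using the Lipschitz versions. These sets increase with $k$, and $\mu(X\setminus A_k)\le2^{1-k}\operatorname{Var}(u)$. On $A_k$, the function $u$ is $2^k$-Lipschitz along $H$. Put $g(x)=\inf\{2^k:x\in A_k\}$. The first inequality follows at once. For the second, choose $k$ with $2^k\le t<2^{k+1}$ and note that $\{g>t\}\subset X\setminus A_k$. $\square$

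## 4. Proof of Theorem 2

**Lemma 7.** *Let $0<\eta<1$, and let $w\in\mathrm{Cyl}$ satisfy $\int(|w|+|\nabla w|)\,d\mu<\eta^2/2$. Then there is $g\in\mathrm{Cyl}$ with $|g|\le\eta$, $|\nabla g|\le\eta$ and $\mu(g\ne w)<\eta$.*

*Proof.* We work on $(\mathbb R^n,\mu_n)$ for a suitable $n$. Put $\theta=\eta/2$. Apply Proposition 5 to $w$ with Lipschitz constant $\theta$, and truncate the result at $\pm\theta$. This gives a $\theta$-Lipschitz function $z$ with $|z|\le\theta$ and
$$\mu_n(z\ne w)\le\theta^{-1}\int|\nabla w|\,d\mu_n+\mu_n(|w|>\theta)<\eta .$$

At almost every point of $\{z=w\}$, the function $z-w$ is differentiable with zero gradient. In particular, $|\nabla w|\le\theta$ there. By Egorov's theorem, there is a compact set $S$ of such points with $\mu_n(\mathbb R^n\setminus S)<\eta$ and
$$\omega(r):=\sup\{|z-w|(x):\operatorname{dist}(x,S)\le r\}=o(r)\qquad(r\downarrow0).$$

Choose a smooth cutoff $0\le\chi\le1$ that equals $1$ on $S$, is supported within distance $r$ of $S$, and satisfies $|\nabla\chi|\le2/r$. Let $z_r$ be the mollification of $z$ at scale $r^2$. Then $g=\chi w+(1-\chi)z_r$ belongs to $C_b^\infty(\mathbb R^n)$ and equals $w$ on $S$. As $r\downarrow0$,
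$$\sup|g|\le\theta+o(1),\qquad\sup|\nabla g|\le\theta+o(1)+\frac2r\big(\omega(r)+\theta r^2\big).$$
Any sufficiently small $r$ works. $\square$

To prove Theorem 2, choose $\lambda'<\lambda$ with $\operatorname{Var}(u)/\lambda'\le\operatorname{Var}(u)/\lambda+\varepsilon/2$. Put $v=P_{\lambda'}u$.

By construction and mollification, $v$ is the $L^1$ limit of functions $v_k\in\mathrm{Cyl}$, $k\ge0$, with $|\nabla v_k|\le\lambda'$. By weak compactness and Mazur's lemma, we may assume that $(\nabla v_k)$ converges strongly in $L^2(\mu;H)$.

Choose $\eta_k>0$ with $\sum_{k\ge1}\eta_k<\min\{1,\lambda-\lambda',\varepsilon/2\}$. After passing to a subsequence, each $w_k=v_k-v_{k-1}$ satisfies the hypothesis of Lemma 7 with $\eta=\eta_k$. Let $g_k$ be the resulting functions, and put
$$f=v_0+\sum_{k\ge1}g_k .$$
This series and the series of gradients converge uniformly. So $f\in\mathcal C^1(X)$ and $|\nabla f|\le\lambda$. Outside a set of measure at most $\varepsilon/2$ we have $g_k=w_k$ for all $k$, and hence $f=v$ almost everywhere there. Now apply (2). $\square$

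## 5. Proof of Theorem 3

### Standard facts

Write $\nu_i=\langle\nu_E,h_i\rangle$ and $D_i1_E=\nu_i|D_\gamma1_E|$. Besides $\operatorname{Var}(1_E)<\infty$, we use the following published results.

**(A) Slicing** ([AMP, Theorem 4.2]; see also [AFR, §2]). Let $I$ be a set of $d$ indices, and decompose $X=Z\oplus\mathbb R^I$ with $Z=\bigcap_{i\in I}\ker\xi_i$. For $\gamma_Z$-a.e. $z$, the section $E_z\subset\mathbb R^I$ has locally finite perimeter. For $i\in I$ and Borel $B\subset X$,
$$D_i1_E(B)=\int_Z\int_{B_z}\phi_d\ d(\partial_i1_{E_z})\ d\gamma_Z(z).$$
When $I=\{i\}$, the same identity holds with both measures replaced by their total variations.

**(B) The Gaussian Poincaré inequality** [Bog]. For $R\in W^{1,2}(\gamma)$, we have $\|R-\int R\,d\gamma\|_2\le\|\nabla R\|_2$.

**(C) Stein's maximal inequality** [St, Chapter III]. Put $T^*\varphi=\sup_{t>0}|T_t\varphi|$. Then $\|T^*\varphi\|_2\le C\|\varphi\|_2$. We apply this to bounded continuous $\varphi$, for which $t\mapsto T_t\varphi(y)$ is continuous on $[0,\infty)$ at every $y$.

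**(D) Representation of the perimeter** [AF, Theorem 1.3]. Suppose $t_i\downarrow0$ satisfies $\sum_i\sqrt{t_i}<\infty$ and $\sum_i\int|T_{t_i}1_E-\frac12|\,d|D_\gamma1_E|<\infty$. Then $|D_\gamma1_E|=\mathcal S^{\infty-1}\llcorner B$, where $B=\{x:T_{t_i}1_E(x)\to\frac12\}$.

**Lemma 8.** *Let $(Y,\gamma_Y)$ be a Wiener space, let $K\subset Y$ be compact, and let $f\in\mathcal C^1(Y)$. For $\gamma_Y$-a.e. $y\in K$, as $t\downarrow0$, we have $T_t1_K(y)\to1$ and*
$$R_t(y'):=\frac{f(e^{-t}y+\sigma_ty')-f(y)}{\sigma_t}-\widehat{\nabla f(y)}(y')\longrightarrow0\quad\text{in }L^2(\gamma_Y).$$

*Proof.* Let $\varphi_k=(1-k\operatorname{dist}(\cdot,K))_+$, with distance taken in the Banach norm, and put $r_k=\varphi_k-1_K$. As $l\to\infty$, the continuous functions $\varphi_k-\varphi_l$ increase pointwise to $r_k$. By (C) and monotone convergence, $\|T^*r_k\|_2\le C\|r_k\|_2\to0$. For $y\in K$ we have $T_t\varphi_k(y)\to1$, so
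$$\limsup_{t\downarrow0}\big(1-T_t1_K(y)\big)\le\inf_kT^*r_k(y).$$
The right side vanishes almost everywhere. This proves the first claim.

For the second claim, note that $\nabla R_t(y')=\nabla f(e^{-t}y+\sigma_ty')-\nabla f(y)$. This is bounded and tends to $0$ for every $y'$. By (B), it remains to show that the mean of $R_t$ tends to $0$. This mean is $(T_tf(y)-f(y))/\sigma_t$.

Let $L$ be the generator of $T_t$, and let $q(s,\cdot)$ be a jointly measurable version of $LT_sf$. By the spectral theorem,
$$\int_0^\infty\|q(s,\cdot)\|_2^2\,ds=\tfrac12\|\nabla f\|_2^2<\infty .$$
So for a.e. $y$ we have $q(\cdot,y)\in L^2(0,\infty)$ and $T_tf(y)-f(y)=\int_0^tq(s,y)\,ds$ for all rational $t>0$. By continuity, the identity holds for all $t>0$. The Cauchy–Schwarz inequality now gives $T_tf(y)-f(y)=o(\sqrt t)=o(\sigma_t)$. $\square$

### Step 1: covering by patches

Fix $j$ and put $Y=\ker\xi_j$. Then $(Y,\gamma_Y)$ is a Wiener space with coordinates $(\xi_i)_{i\ne j}$. For rationals $a<b$, define
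$$\ell(y)=\int_a^b1_E(y+sh_j)\,ds .$$

We claim that $\ell$ has finite variation on $Y$. Choose $u_k\in\mathrm{Cyl}$ with $u_k\to1_E$ in $L^1(\gamma)$ and $\sup_k\|\nabla u_k\|_{L^1(\gamma)}<\infty$. The functions $\ell_k(y)=\int_a^bu_k(y+sh_j)\,ds$ are cylindrical on $Y$. With $C=1/\min_{[a,b]}\phi_1$, they satisfy
$$\|\ell_k-\ell\|_{L^1(\gamma_Y)}\le C\|u_k-1_E\|_{L^1(\gamma)},\qquad\|\nabla\ell_k\|_{L^1(\gamma_Y)}\le C\|\nabla u_k\|_{L^1(\gamma)} .$$
This proves the claim.

Put $\tau_+=b-\ell$ and $\tau_-=a+\ell$. For a sign $\kappa$, let $A^\kappa_{a,b}$ be the set of $y\in Y$ such that $\tau_\kappa(y)\in(a,b)$ and
$$1_E(y+sh_j)=1_{\{\kappa(s-\tau_\kappa(y))>0\}}\qquad\text{for a.e. }s\in(a,b).\tag{8}$$
This set is Borel, by Fubini's theorem. Apply Theorem 2 to $\tau_\kappa$, with $\lambda\to\infty$ and $\varepsilon\to0$, and use inner regularity. We obtain countably many compact sets $K\subset A^\kappa_{a,b}$ that cover $A^\kappa_{a,b}$ up to a $\gamma_Y$-null set. On each of them, $\tau_\kappa$ agrees with some $f\in\mathcal C^1(Y)$.

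Each pair $(K,f)$ defines a patch. Let $\Sigma_0$ be the union of these patches over all $j,a,b,\kappa$.

By (A), for a.e. $y\in Y$ the section $E_y\subset\mathbb R$ is equivalent to a locally finite union of intervals. The measure $|\partial_j1_{E_y}|$ counts its jump points. Each jump point is the only one in some rational interval $(a,b)$. In that case $y\in A^\kappa_{a,b}$ for one sign $\kappa$, and the jump point is $\tau_\kappa(y)$.

There are only countably many triples $(a,b,\kappa)$. Hence, for a.e. $y$, all jump points of $E_y$ lie in $(\Sigma_0)_y$. By (A), $|D_j1_E|(X\setminus\Sigma_0)=0$. This holds for every $j$, and $|\nu_E|=1$. Therefore $|D_\gamma1_E|(X\setminus\Sigma_0)=0$.

### Step 2: the normal and the area formula

Fix one of these patches $\Gamma$, with data $j,a,b,\kappa,K,f$. Let $S\supset\Gamma$ be the entire graph of $f$.

For $i\ne j$, apply (A) with $I=\{i,j\}$. Each section $S_z$ is the planar $C^1$ curve $r\mapsto(r,f(z+rh_i))$, with tangent vector $(1,\partial_{h_i}f)$. The normal of $E_z$ is orthogonal to this curve at $|D1_{E_z}|$-a.e. point of the curve. This follows from De Giorgi's theorem in the plane and the locality of approximate tangent lines [AFP, Theorem 3.59 and §2.11].

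Integrating in $z$ gives $\nu_i+\nu_j\,\partial_{h_i}f=0$ at $|D_\gamma1_E|$-a.e. point of $S$. Since $i\neq j$ was arbitrary, almost everywhere on $S$ we have
$$\nu_E=\nu_j\,(h_j-\nabla f),\qquad|\nu_j|=(1+|\nabla f|^2)^{-1/2}.\tag{9}$$

Now apply (A) with $I=\{j\}$. By (8), the measure $\nu_j|D_\gamma1_E|\llcorner\Gamma$ is the image of $\kappa\,\phi_1(f)\,\gamma_Y\llcorner K$ under $y\mapsto y+f(y)h_j$. Together with (9), this gives both formulas of part 2 for $\Gamma$.

### Step 3: blow-up

Keep the same patch. Let $y\in K$ satisfy the conclusions of Lemma 8, and put $x=y+f(y)h_j$. Let $x'=y'+s'h_j$ have law $\gamma$, so that $y'$ and $s'$ are independent. Then
$$e^{-t}x+\sigma_tx'=y_t+s_th_j,\qquad y_t=e^{-t}y+\sigma_ty',\qquad s_t=e^{-t}f(y)+\sigma_ts'.$$

The event $\{y_t\in K,\ s_t\in(a,b)\}$ has probability tending to $1$, because $T_t1_K(y)\to1$ and $f(y)\in(a,b)$. Identity (8) holds at *every* point of $K$. Also, $s_t$ is independent of $y_t$ and has a density. So almost surely on this event,
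$$1_{E_{x,t}}(x')=1_{\{\kappa(s_t-f(y_t))>0\}} .$$

By Lemma 8 and the relation $1-e^{-t}=o(\sigma_t)$,
$$\frac{s_t-f(y_t)}{\sigma_t}\longrightarrow s'-\widehat{\nabla f(y)}(y')\qquad\text{in }L^2(\gamma).$$
The limit is a nondegenerate Gaussian variable, so it has no atom at $0$. Hence $1_{E_{x,t}}$ converges in $L^1(\gamma)$ to the indicator of the half-space with inner normal $\kappa(h_j-\nabla f(y))$. By Step 2, the exceptional points $y$ give a $|D_\gamma1_E|$-null subset of $\Gamma$, and this direction is $\nu_E(x)$ almost everywhere. With Step 1, this proves part 3.

Now replace each $K$ by countably many compact subsets that consist of such points $y$ and exhaust $K$ up to a $\gamma_Y$-null set. Let $\Sigma$ be the union of the resulting patches. By Step 2, $|D_\gamma1_E|(\Sigma_0\setminus\Sigma)=0$. So parts 1 and 2 hold for $\Sigma$, and $\Sigma\subset\mathcal FE$.

### Step 4: the representation formula

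Half-spaces through the origin have measure $1/2$, so $\mathcal FE\subset E^{1/2}$. By part 3 and dominated convergence, there is a sequence $(t_i)$ as in (D). The corresponding Borel set $B$ satisfies
$$\Sigma\subset\mathcal FE\subset E^{1/2}\subset B,\qquad\mathcal S^{\infty-1}(B\setminus\Sigma)=|D_\gamma1_E|(X\setminus\Sigma)=0 .$$
Thus all four sets agree up to an $\mathcal S^{\infty-1}$-null set, and part 4 follows from (D). $\square$
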